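\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CFB}{C_{\mathrm{FB}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Feedback Capacity of Gaussian Multiple Access Channels Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
With one sender, the feedback capacity of a Gaussian channel with finite-order noise is the value of a finite-dimensional convex program. It is shown that no such characterization exists for several senders. For memoryless Gaussian multiple access channels with four multiple-antenna senders, noiseless output feedback, and rational parameters, no algorithm approximates the sum capacity to within any fixed number of bits, and no algorithm lists upper bounds converging to it. This holds for the Shannon capacity over all codes, linear or not. The main ingredient is a converse for weakly correlated noise. From any code whose rate is near the cooperative water-filling rate, it extracts causal matrices that behave like the filters of a Schalkwijk--Kailath scheme. For a suitable noise covariance, such matrices yield approximate quantum 3-colorings of a given graph, which brings in the theorem $\mathrm{MIP}^*=\mathrm{RE}$.
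\end{abstract}

\section{Introduction}

Suppose that $K$ senders share one receiver, which observes
\[
Y_t=X_t+Z_t\in\R^m,\qquad t=1,2,\ldots,
\]
where the noise vectors $Z_t$ are i.i.d.\ Gaussian with mean zero and covariance $N\succ0$. The $m$ coordinates, called \emph{antennas}, are partitioned into sets $I_k$, and sender $k$ controls the part $X_{k,t}$ of $X_t$ indexed by $I_k$. After whitening, this is the usual multiple-antenna multiple access channel. The messages $W_k$ are independent and uniform on finite sets. A feedback code of block length $n$ consists of a decoder and encoders $X_{k,t}=X_{k,t}(W_k,Y^{t-1})$ with
\[
\frac1n\sum_{t=1}^n\E|X_{k,t}|^2\le P_k .
\]
The feedback sum capacity $\CFB$ is the supremum of the total rates attainable with vanishing average probability of error. Rates are in nats. We call the channel \emph{rational} if $N$ and the powers $P_k$ are rational.

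Without feedback, the sum capacity is found by water-filling~\cite{YRBC}. With feedback and a single sender, the problem is solved even when the noise has memory. Cover and Pombra~\cite{CP} expressed the capacity as a limit of $n$-block problems. Kim~\cite{Kim} removed the limit, obtaining a variational formula for stationary noise and a finite-dimensional one for autoregressive moving average noise. Sabag, Kostina, and Hassibi~\cite{SKH} gave a finite-dimensional convex program for multiple antennas and state-space noise. A gap in one step of~\cite{Kim}, noticed by Derpich and {\O}stergaard, has recently been closed~\cite{FS,SXH}.

For several senders there is likewise a limiting expression~\cite{Kramer03}, and one would like to remove that limit too. We prove in Theorem~\ref{thm:main} that this is impossible, already for $K=4$ and noise that is independent over time:
\begin{quote}
\emph{No algorithm takes a rational four-sender channel and a rational number $r$ and halts exactly when $\CFB<r$. In particular, no algorithm approximates $\CFB$ to within any fixed additive constant.}
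\end{quote}
Thus no formula that can be evaluated to prescribed accuracy gives the feedback capacity of these channels. Moreover, every effectively listed family of outer bounds, however many auxiliary variables or letters it uses, leaves a gap on some channel. The number of antennas is part of the input.

Exact results on this channel begin with Ozarow~\cite{Ozarow}, who found the capacity region for two senders and a scalar output by extending the Schalkwijk--Kailath scheme~\cite{SK}. Pombra and Cover~\cite{PC} bounded the gain from feedback under colored noise. Kramer~\cite{Kramer02} constructed linear codes for more senders, and Ardestanizadeh, Wigger, Kim, and Javidi~\cite{AWKJ} proved them sum-rate optimal among linear codes when the powers are equal. Sula, Gastpar, and Kramer~\cite{SGK} removed the restriction to linear codes, using the dependence balance argument of Hekstra and Willems~\cite{HW}. Gohari and Kramer~\cite{GK} developed that argument further with auxiliary receivers.

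Uncomputability is known for point-to-point channels with memory~\cite{EP,BGSP}. The work closest to ours is that of Wydaeghe~\cite{Wyd}, which also surveys recent results for discrete memoryless networks. It uses $\mathrm{MIP}^*=\mathrm{RE}$~\cite{JNVWY} to construct Gaussian interference channels with many users, and relay networks with many relays, whose capacities are noncomputable. Those networks have no feedback, and the construction rests on senders that avoid interference at separate receivers. Here there is one receiver, and without feedback the capacity is computable. The difficulty comes entirely from feedback, which lets the senders converse, distill common randomness, and adapt to the past outputs in arbitrary nonlinear ways. The converse must cover all of this.

We handle it by making the noise correlation between senders small, of order $\eps$. Gaussian side information then makes the senders exactly independent, and the conditional covariances between noise and output play the role of linear filters (Theorem~\ref{thm:converse}). Several ingredients are borrowed. Removing a quadratic interaction by a Gaussian observation is the Hubbard--Stratonovich device, familiar from stochastic localization~\cite{Eldan}. Comparing the covariance processes of two independent localizations is an idea of Eldan and Mikulincer~\cite{EM}. The bound on what the senders learn about each other is the standard public discussion argument~\cite{AC,Maurer}, a form of dependence balance. The matrix problem that we reach is an interpolation problem for factorizable maps in the sense of~\cite{HM}.

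Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:water} introduces the channels. Section~\ref{sec:linear} gives a condition under which linear codes nearly attain the cooperative rate. Section~\ref{sec:converse} derives a similar condition from arbitrary codes. Section~\ref{sec:graph} encodes a graph in these conditions and proves the main theorem.

\section{Mathematical Preliminaries}\label{sec:prelim}

\subsection{Quantum Colorings}

A \emph{quantum 3-coloring} of a finite graph in dimension $d$ assigns to each vertex $v$ orthogonal projections $\Pi_{v,c}$ on $\mathbb C^d$, $c\in\mathbb Z_3$, that sum to $I$. Its \emph{defect} is
\[
\frac1d\sum_{\text{edges }uv}\ \sum_{c}\tr(\Pi_{u,c}\Pi_{v,c}).
\]

\begin{lemma}[\cite{JNVWY,Harris}]\label{lem:color}
From a Turing machine one can compute a graph with the following properties. If the machine halts, the graph has a quantum 3-coloring of defect zero in some finite dimension. Otherwise the infimum of the defect over all dimensions and colorings is positive.
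\end{lemma}

This combines two known theorems. The first produces a synchronous game that has a perfect finite-dimensional strategy if the machine halts, and synchronous quantum value at most $1/2$ otherwise; see~\cite{JNVWY}, or \cite[Theorem 1.1]{BCV} for this form. The second~\cite{Harris} turns a synchronous game into a 3-coloring game. It preserves, in both directions, the existence of perfect finite-dimensional strategies and of perfect limits of such strategies. A quantitative version appears in~\cite{Harris2}.

\subsection{Two Inequalities}

We write $\KL$ for relative entropy and $\gamma$ for the standard Gaussian law in any dimension. Pinsker's inequality will be used in the form
\[
|\E_Pf-\E_Qf|^2\le2b^2\,\KL(P\|Q)\qquad\text{if }|f|\le b .
\]
The norm $\|\cdot\|$ is the operator norm, and $\|\cdot\|_F$ is the Frobenius norm.

\begin{lemma}\label{lem:hermite}
Let $G,G'$ be centered jointly Gaussian vectors, each with covariance $\kappa I$, and let $A=\E\,G{G'}\tp$. For smooth bounded $f,g$ with square-integrable gradients,
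\[
\bigl|\cov(f(G),g(G'))-\E[\nabla f(G)\tp A\nabla g(G')]\bigr|
\le\frac{\|A\|^2}{\kappa}\bigl(\E|\nabla f(G)|^2\;\E|\nabla g(G')|^2\bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
By padding and a singular value decomposition, we may assume that the pairs $(G_j,G'_j)$ are independent, with correlations $\rho_j$ satisfying $|\rho_j|\le\|A\|/\kappa\le1$. Let $f_\nu,g_\nu$ be the coefficients in the orthonormal Hermite basis. The two terms on the left are $\sum_{\nu\ne0}\rho^\nu f_\nu g_\nu$ and $\sum_\nu|\nu|\rho^\nu f_\nu g_\nu$. They agree in degree one, so their difference is at most $(\|A\|/\kappa)^2\sum_\nu|\nu||f_\nu g_\nu|$. Apply the Cauchy--Schwarz inequality and $\sum_\nu|\nu|f_\nu^2=\kappa\,\E|\nabla f|^2$.
\end{proof}

\subsection{Matrices Indexed by Antenna and Time}

Let $A$ have rows and columns indexed by pairs (antenna, time), with times $1,\ldots,n$. We call $A$ \emph{causal} if its entry in row $(i,s)$ and column $(i',t)$ vanishes for $s>t$, and \emph{strictly causal} if it vanishes for $s\ge t$. The block in which both times equal $t$ is denoted by $A[t]$. A matrix $B$ indexed by antennas alone acts as $B\otimes I_n$ when multiplied with such matrices. For random matrices we put
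\[
\overline A=\frac1n\sum_t\E A[t],\qquad
\ip A{A'}=\frac1n\E\tr(A\tp A'),\qquad \|A\|_2^2=\ip AA .
\]

\section{Water-Filling for Weakly Correlated Noise}\label{sec:water}

A \emph{design} consists of the sets $I_k$, rational numbers $\sigma_i\in[0,1)$, and a rational symmetric $m\times m$ matrix $H$ whose diagonal blocks $H_{kk}$ vanish. Antennas with $\sigma_i=0$ are called \emph{source antennas}. We require each sender to have a \emph{spare antenna}, with $\sigma_i=1/2$ and a zero row in $H$.

For small $\eps>0$, let $\sigma_i(\eps)=\eps$ on source antennas and $\sigma_i(\eps)=\sigma_i$ elsewhere. The design and $\eps$ define a channel by
\begin{equation}\label{eq:channel}
Z_{i,t}=\sigma_i(\eps)\Theta_{i,t},\qquad
\Theta_t\sim\mathcal N\bigl(0,(I-\eps H)^{-1}\bigr),\qquad
P_k=\sum_{i\in I_k}(1-N_{ii}).
\end{equation}
It is rational if $\eps$ is. For small $\eps$ we have $N\prec I$. Fully cooperating senders would then water-fill to the level $1$ and attain the rate
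\[
C^*=-\tfrac12\log\det N .
\]
Separate senders can approach this rate only by making the output white.

\begin{lemma}\label{lem:white}
If $\CFB\ge C^*-\eps^3$, then some feedback code satisfies $\KL(P_{Y^n}\|\gamma)\le2\eps^3n$.
\end{lemma}
\begin{proof}
Since $Z_t$ is independent of $X_t$, the power constraints give $\E|Y^n|^2\le nm$. Hence $h(Y^n)\le\frac{nm}2\log2\pi e-\KL(P_{Y^n}\|\gamma)$. With $W$ the tuple of messages,
\[
I(W;Y^n)=h(Y^n)-h(Z^n)\le nC^*-\KL(P_{Y^n}\|\gamma).
\]
By Fano's inequality, some code has $I(W;Y^n)\ge n(C^*-2\eps^3)$.
\end{proof}

\section{Linear Feedback Coding Schemes}\label{sec:linear}

In the following statement, $T_k$ has rows and columns indexed by $I_k\times\{1,\ldots,n\}$. It is the filter from the noise to the output on the antennas of sender $k$.

\begin{prop}\label{prop:linear}
From a design and an integer $c$ one can compute $\eps_0>0$ such that the following holds for $\eps\le\eps_0$. Suppose that for every $n$ there are deterministic causal matrices $T_k$ such that
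\begin{enumerate}
\item $\|T_k\|\le1$ and $T_k[t]=\diag(\sigma_i(\eps):i\in I_k)$ for all $t$;
\item the rows and columns of the spare antennas have no off-diagonal entries;
\item $\|(T_k\tp H_{kl}T_l)[t]\|\le c\eps$ for all $k\ne l$ and all $t\ge t_1$, where $t_1$ does not depend on $n$.
\end{enumerate}
Then $\CFB\ge C^*-\eps^3$.
\end{prop}

\begin{proof}
Let $T=\bigoplus_kT_k$, and let $V_k\sim\mathcal N(0,I-T_k\tp T_k)$ be independent of one another and of the noise. Put $\hat Y=V+T\tp\Theta$ and $\hat X=\hat Y-Z$, as in~\cite{CP}. Then $\hat X_{k,t}$ depends only on $V_k$ and the past noise on $I_k$, which sender $k$ knows from the feedback. The senders transmit
\[
X_t=\hat X_t-\E[\hat X_t\mid\hat Y^{t-1}].
\]
The output $Y_t$ is the innovation of $\hat Y_t$. So $\hat Y^{t-1}$ is a linear function of $Y^{t-1}$, and this is a valid feedback strategy.

Assume $\eps\|H\|\le1/4$. The covariance of $\hat Y$ is $I+\Delta$, where
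\[
\|\Delta\|\le2\eps\|H\|,\qquad \|\Delta-\eps T\tp HT\|\le2\eps^2\|H\|^2 .
\]
The covariance $\Sigma_t$ of $Y_t$ is a Schur complement, so $\|\Sigma_t-I-\Delta[t]\|\le2\|\Delta\|^2$. Thus $\|\Sigma_t-I\|\le1/2$ for all $t$ when $\eps$ is small, and
\[
\|\Sigma_t-I\|\le(Kc+10\|H\|^2)\,\eps^2\qquad\text{for }t\ge t_1 .
\]
Since $\cov(X_t)=\Sigma_t-N$, sender $k$ uses power $P_k+a_k$, where $a_k=\frac1n\sum_t\sum_{i\in I_k}(\Sigma_t-I)_{ii}$. For $n$ large enough, $a_k=O(\eps^2)$ and
\[
\frac1nI(V;Y^n)=C^*+\frac1{2n}\sum_t\log\det\Sigma_t\ge C^*+\frac12\sum_ka_k-O(\eps^4).
\]
Each spare antenna is independent of everything else. Change its input variance from $3/4$ to $3/4-a_k-\eps^4$. All power constraints now hold strictly, and the rate changes by $\frac12\sum_k\log(1-a_k-\eps^4)$. The resulting rate is at least $C^*-O(\eps^4)$. All implied constants are explicit in $m$, $c$, and $\|H\|$, so we can compute $\eps_0$ below which this loss is less than $\eps^3$ and \eqref{eq:channel} is valid.

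Finally, the map from $(V_k)_k$ to $Y^n$ is a Gaussian multiple access channel without feedback. Over many independent blocks, independent Gaussian codebooks achieve every sum rate below $I(V;Y^n)$ per block~\cite{EK}. By the law of large numbers in $L^1$, the expected powers given the codebooks converge in probability to the values above. So some codebooks are both reliable and within the power constraints.
\end{proof}

\section{Matrix Description of Arbitrary Feedback Codes}\label{sec:converse}

We now show that every good code, linear or not, gives rise to similar matrices. They are random, and they are contractions only on average. Property (c) below compensates for this.

\begin{theorem}\label{thm:converse}
Fix a design and $\eta\in(0,1)$. For all sufficiently small $\eps$, if $\CFB\ge C^*-\eps^3$, then there exist $n$ and random causal matrices $T_k$, indexed by $I_k\times\{1,\ldots,n\}$, such that for all senders $k\ne l$:
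\begin{enumerate}
\item[(a)] $\E\,T_kT_k\tp\preceq(1+\eta)I$;
\item[(b)] $\frac1n\sum_t\E\|T_k[t]-\diag(\sigma_i:i\in I_k)\|_F^2\le\eta$;
\item[(c)] $\|T_k\tp BT_l\|_2\le(1+\eta)\|B\|_F$ for every deterministic $B\in\R^{I_k\times I_l}$;
\item[(d)] every entry of $\overline{T_k\tp H_{kl}T_l}$ has absolute value at most $\eta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the code of Lemma~\ref{lem:white}. Choose $b\ge1$ with $m\,\gamma\{y\in\R:|y|\ge b\}\le\eta/2$, and let $F_{i,t}$ be $Y_{i,t}$ clipped to $[-b,b]$. Put $\kappa=\sqrt\eps$. Implied constants depend only on the design and $\eta$, never on $n$ or the code.

Under $\gamma$, the clipped coordinates are independent and centered, with variance at most $1$. The chain rule and Pinsker's inequality therefore give, for $i\ne i'$,
\begin{equation}\label{eq:white}
\sum_t\E\bigl(\E[F_{i,t}\mid Y^{t-1}]\bigr)^2=O(\eps^3n),\qquad
\sum_t|\E F_{i,t}F_{i',t}|=O(\eps^{3/2}n).
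\end{equation}

From here on, $\Theta_k$ denotes the vector $(\Theta_{i,t}:i\in I_k,\ t\le n)$, and similarly for $G_k$ and $\Xi_k$ below. Let $U_k=(W_k,\Theta_k)$. Write $U$ for the tuple of all $U_k$, and $U_{-k}$ for the tuple without $U_k$. The output $Y_{k,t}$ on $I_k$ is a function of $(U_k,Y^{t-1})$, and $Y^n$ is a function of $U$.

\emph{Step 1: Side information that separates the senders.}
For small $\eps$ the matrix $\Lambda=\kappa I+\eps H$ is positive definite. Let
\[
\Xi_t=\Lambda\Theta_t+G_t,\qquad \G_t=\sigma(\Xi_1,\ldots,\Xi_n,Y^t),
\]
where the $G_t$ are i.i.d.\ $\mathcal N(0,\Lambda)$ and independent of $U$. Since $(I-\eps H)+\Lambda=(1+\kappa)I$, the density of $\Theta$ given $\Xi$ is proportional to $\exp(\Xi\cdot\theta-(1+\kappa)|\theta|^2/2)$. Thus the coordinates of $\Theta$ are independent given $\Xi$, each with variance $1/(1+\kappa)$.

Once $Y^t$ is fixed, each value of $W_k$ determines the coordinates of $\Theta_k$ up to time $t$, by a change of variables with constant Jacobian. It follows that \emph{the $U_k$ are independent given $\G_t$}, with laws proportional to
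\begin{equation}\label{eq:tilt}
\exp(\Xi_k\cdot\theta_k)\,\lambda_{k,t}(dw_k,d\theta_k).
\end{equation}
Here $\lambda_{k,t}$ is a finite mixture of possibly degenerate Gaussian measures. It depends on $(Y^{t-1},Y_{k,t})$ and not on $\Xi$. For $i\in I_k$ define
\[
\mu_{i,t}=\E[F_{i,t}\mid\G_{t-1}],\qquad c_{i,t}=\cov(\Theta_k,F_{i,t}\mid\G_{t-1}).
\]
By \eqref{eq:tilt}, $\mu_{i,t}$ is a function of $(Y^{t-1},\Xi_k)$. It is smooth in $\Xi_k$, with gradient $c_{i,t}$.

The side information is weak: $I(\Xi;Y^n)\le I(\Xi;\Theta)=O(\kappa n)$. Hence
\begin{equation}\label{eq:weak}
\sum_t\E\,\KL(P_{Y_t\mid\G_{t-1}}\|\gamma)=\KL(P_{Y^n}\|\gamma)+I(\Xi;Y^n)=O(\kappa n).
\end{equation}
Let $A_t\in\G_{t-1}$ be the event that $\cov(F_{k,t}\mid\G_{t-1})\preceq(1+\eta)I$ for all $k$, where $F_{k,t}=(F_{i,t})_{i\in I_k}$. Pinsker's and Markov's inequalities give
\begin{equation}\label{eq:small}
\sum_t\E\mu_{i,t}^2=O(\kappa n),\qquad \sum_t\Pr(A_t^c)=O(\kappa n).
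\end{equation}
Let $C_k$ be the matrix with columns $c_{i,t}$, $i\in I_k$, $t\le n$. \emph{We define $T_k$ as the matrix with columns $1_{A_t}c_{i,t}$.}

\emph{Step 2: Causality and property (b).}
Given $\G_{t-1}$, the noise coordinates at times $t,t+1,\ldots,n$ are independent of one another and of $X_t$. So $C_k$ and $T_k$ are causal. Gaussian integration by parts shows that $C_k[t]$ is diagonal, with entries
\[
\frac{\sigma_i(\eps)}{1+\kappa}\Pr\{|Y_{i,t}|<b\mid\G_{t-1}\}\in[0,1].
\]
By \eqref{eq:white}--\eqref{eq:small} and the choice of $b$, the left side of (b) is at most $\eta/2+O(\sqrt\kappa)$.

\emph{Step 3: Properties (a) and (c).}
Put $\Gamma_{k,t}=\cov(\Theta_k\mid\G_t)$, so that $\Gamma_{k,0}=I/(1+\kappa)$. By the law of total covariance,
\[
\Delta_{k,t}:=\Gamma_{k,t-1}-\E[\Gamma_{k,t}\mid\G_{t-1}]
=\cov\bigl(\E[\Theta_k\mid\G_t]\bigm|\G_{t-1}\bigr).
\]
Since $F_{k,t}$ is $\G_t$-measurable, the Cauchy--Schwarz inequality gives
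\[
\sum_{i\in I_k}c_{i,t}c_{i,t}\tp\preceq\|\cov(F_{k,t}\mid\G_{t-1})\|\,\Delta_{k,t}.
\]
Summing over $t$, we obtain
\begin{equation}\label{eq:bessel}
T_kT_k\tp\preceq(1+\eta)Q_k,\qquad C_kC_k\tp\preceq mb^2Q_k,
\end{equation}
where
\[
Q_k:=\Gamma_{k,n}+\sum_t\Delta_{k,t}
=\frac{I}{1+\kappa}+\sum_t\bigl(\Gamma_{k,t}-\E[\Gamma_{k,t}\mid\G_{t-1}]\bigr).
\]
The last sum consists of square-integrable martingale differences. Thus $\E Q_k=I/(1+\kappa)$, which proves (a).

The differences of distinct senders $k$ and $l$ are uncorrelated. At distinct times this is the martingale property. At the same time $t$, they are functions of $(\G_{t-1},Y_{k,t})$ and $(\G_{t-1},Y_{l,t})$ by \eqref{eq:tilt}, so they are independent given $\G_{t-1}$. Therefore
\[
\E\tr(Q_kBQ_lB\tp)=n\|B\|_F^2/(1+\kappa)^2 .
\]
Now $\|T_k\tp BT_l\|_F^2=\tr(T_kT_k\tp BT_lT_l\tp B\tp)$, and the trace of a product of two positive semidefinite matrices is monotone in each. So \eqref{eq:bessel} proves (c). The same argument gives
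\begin{equation}\label{eq:crude}
\|C_k\|_2=O(1),\qquad\|C_k\tp H_{kl}C_l\|_2=O(1).
\end{equation}

\emph{Step 4: The senders know little about one another.}
Let $\Xi_k^\circ=\kappa\Theta_k+G_k$, and let $\mathcal B$ be either the trivial $\sigma$-field or $\sigma(\Xi_k^\circ)$. Given $Y^{t-1}$, the output $Y_{k,t}$ is a function of $U_k$, and the rest of $Y_t$ is a function of $U_{-k}$. The chain rule gives
\[
I(U_k;U_{-k}\mid\mathcal B,Y^{t-1})\ge I(Y_{k,t};U_{-k}\mid\mathcal B,Y^{t-1})+I(U_k;U_{-k}\mid\mathcal B,Y^t).
\]
Because $\Xi_k^\circ$ is independent of $U_{-k}$ given $U_k$, we also have $I(U_k;U_{-k}\mid\mathcal B)\le I(U_k;U_{-k})=O(\eps^2n)$. Telescoping and applying Pinsker's inequality, we get for $i\in I_k$
\begin{equation}\label{eq:db}
\sum_t\E\bigl(\E[F_{i,t}\mid\mathcal B,U_{-k},Y^{t-1}]-\E[F_{i,t}\mid\mathcal B,Y^{t-1}]\bigr)^2=O(\eps^2n).
\end{equation}
Taking $\mathcal B$ trivial and using \eqref{eq:white}, we find that $\nu_{i,t}:=\E[F_{i,t}\mid U_{-k},Y^{t-1}]$ satisfies
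\begin{equation}\label{eq:nu}
\sum_t\E\nu_{i,t}^2=O(\eps^2n).
\end{equation}
Now take $\mathcal B=\sigma(\Xi_k^\circ)$. The pairs $(\Xi_k^\circ,U_{-k})$ and $(\Xi_k,U_{-k})$ determine each other. By Step 1, $\E[F_{i,t}\mid\G_{t-1},U_{-k}]=\mu_{i,t}$, which is a function of $(\Xi_k,Y^{t-1})$. So the first conditional expectation in \eqref{eq:db} equals $\mu_{i,t}$. The second is $\mu_{i,t}^\circ:=\E[\mu_{i,t}\mid\Xi_k^\circ,Y^{t-1}]$, and
\begin{equation}\label{eq:local}
\sum_t\E(\mu_{i,t}-\mu_{i,t}^\circ)^2=O(\eps^2n).
\end{equation}

\emph{Step 5: Property (d).}
Let $i\in I_k$ and $i'\in I_l$, and suppress the index $t$. Conditional independence given $\G_{t-1}$ yields
\begin{equation}\label{eq:split}
\E F_iF_{i'}=\E\mu_i\mu_{i'}=\E\cov(\mu_i,\mu_{i'}\mid U)+\E\bigl[\E[\mu_i\mid U]\,\mu_{i'}\bigr].
\end{equation}
Given $U$, the outputs are fixed, and $\mu_i,\mu_{i'}$ are functions of $G_k,G_l$ with gradients $c_i,c_{i'}$. These two Gaussian vectors have covariance $\kappa I$ and cross-covariance $\eps H_{kl}$. By Lemma~\ref{lem:hermite} and \eqref{eq:crude}, the first term of \eqref{eq:split} sums over $t$ to
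\[
\eps\sum_t\E\,c_{i,t}\tp H_{kl}c_{i',t}+O(\eps^2n/\kappa).
\]

For the second term, put $g=\E[\mu_i^\circ\mid U]$. Since $G_k$ is independent of $U$, the variable $g$ is a function of $(U_k,Y^{t-1})$, and $\E g^2\le\E\mu_i^2$. It is independent of $F_{i'}$ given $\G_{t-1}$, and it is a function of $(U_{-l},Y^{t-1})$. Hence
\[
\E g\mu_{i'}=\E gF_{i'}=\E g\nu_{i'} .
\]
The second term of \eqref{eq:split} is therefore bounded in absolute value by
\[
\bigl(\E\mu_i^2\;\E\nu_{i'}^2\bigr)^{1/2}+\bigl(\E(\mu_i-\mu_i^\circ)^2\;\E\mu_{i'}^2\bigr)^{1/2}.
\]
By \eqref{eq:small}, \eqref{eq:nu}, and \eqref{eq:local}, this sums to $O(\eps\sqrt\kappa\,n)$.

Combining these estimates with \eqref{eq:white} and dividing by $\eps n$, we obtain
\[
\Bigl|\frac1n\sum_t\E\,c_{i,t}\tp H_{kl}c_{i',t}\Bigr|
=O\bigl(\sqrt\eps+\eps/\kappa+\sqrt\kappa\bigr)=O(\eps^{1/4}).
\]
Inserting the factors $1_{A_t}$ changes the left side by at most
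\[
\Bigl(\frac1n\sum_t\Pr(A_t^c)\Bigr)^{1/2}\|C_k\tp H_{kl}C_l\|_2=O(\sqrt\kappa).
\]
This proves (d) for small $\eps$.
\end{proof}

\section{Channels That Encode a Graph}\label{sec:graph}

\subsection{The Design}

Fix a graph. Introduce \emph{labels} $(v,c)$ and $(e,c)$ for all vertices $v$, edges $e$, and colors $c$. Form the \emph{triples}
\[
\{(v,0),(v,1),(v,2)\}\ \text{ for each }v,\qquad
\{(u,c),(v,c),(e,c)\}\ \text{ for each }e=uv\text{ and each }c .
\]
Number the labels $a=1,\ldots,a_{\max}$ and the triples $j=1,\ldots,\ell$. We use two index sets of size $3\ell$,
\[
\mathcal S=\{(j,i):1\le j\le\ell,\ 1\le i\le3\},\qquad
\mathcal A=\{(j,a):a\text{ belongs to triple }j\}.
\]
On either set, let $D$ be the diagonal matrix with entry $j$ at $(j,\cdot)$. Define matrices $J_k$ on $\mathcal S$ and $J_k'$ on $\mathcal A$ by $J_1=D$, $J_1'=D$, and
\[
(J_2)_{(j,i),(j',i')}=(1+\delta_{jj'})\delta_{ii'},\qquad
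(J_2')_{(j,a),(j',a')}=(1+\delta_{jj'})\delta_{aa'} .
\]
Note that $J_k\succeq I$ and $\tr J_k=\tr J_k'$.

Let $\delta\in\{1/2,1/3,\ldots\}$ be a parameter. With $\phi(x)=\bigl(\frac{1-x^2}{1+x^2},\frac{2x}{1+x^2}\bigr)$, define three rational points on the unit circle,
\[
(\sigma_0,\beta_0)=\phi(\delta^2),\qquad(\beta_1,\sigma_1)=\phi(\delta),\qquad(\sigma_*,\beta_*)=\phi(\delta^3).
\]
Thus $\beta_0$, $\sigma_1$, and $\beta_*$ are of order $\delta^2$, $\delta$, and $\delta^3$. Put
\[
M=\delta^{-7},\qquad\omega=1-\beta_*^2/\sigma_*^2,\qquad r_p=\sigma_0\omega^{p-1}\quad(1\le p\le M).
\]

There are four senders, numbered $0,1,2,3$. Besides its spare antenna, each has source antennas indexed by $\mathcal S$. The other antennas are as follows.
\begin{itemize}
\item Senders $0,1,2$ have \emph{test antennas} indexed by $\mathcal A$. Their noise level is $\sigma_0$ for sender $0$, and $\sigma_1$ for senders $1$ and $2$.
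\item Senders $0$ and $3$ have $M$ levels of \emph{drain antennas}. Each level is indexed by $\mathcal A$ and has noise level $\sigma_*$.
\end{itemize}
The only nonzero blocks of $H$ are $H_{0k}$ and their transposes. They couple only antennas of the same kind and level:
\[
\begin{array}{lll}
H_{0k}\ (k=1,2): & J_k\text{ on sources}, & -\dfrac{\beta_0\beta_1}{\sigma_0\sigma_1}J_k'\text{ on tests};\\[1em]
H_{03}: & D\text{ on sources}, & -\dfrac{\beta_*^2}{\sigma_*^2}\,r_pD\text{ on drain level }p.
\end{array}
\]

Informally, the source antennas hand the senders weakly correlated private vectors, and whitening the other antennas requires correlated inputs. Senders $1$ and $2$ have a high signal-to-noise ratio on the tests, so each use exhausts one direction of their source. Sender $0$ has a very low one, so the tests create almost no new correlation. The drains claim the rest of the source of sender $0$, which limits what that sender can put into the tests.

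\subsection{From Colorings to Codes}

\begin{prop}\label{prop:complete}
From the graph and $\delta$ one can compute $\eps_0>0$ such that, if the graph has a quantum 3-coloring of defect zero, then $\CFB\ge C^*-\eps^3$ for all $\eps\le\eps_0$.
\end{prop}

\begin{proof}
Regard the coloring as acting on a real space $\R^d$, and replace $\Pi_{v,c}$ by $\bigoplus_{s\in\mathbb Z_3}\Pi_{v,c+s}$. Put $\Pi_{e,c}=I-\Pi_{u,c}-\Pi_{v,c}$ for $e=uv$. Each label $a$ now has a real projection of rank $d$ on $\R^3\otimes\R^d$, and the projections in each triple sum to $I$. Choose an orthonormal basis $x_{a,1},\ldots,x_{a,d}$ of the range for each label.

For $\alpha=(j,a)\in\mathcal A$ and an integer $t$, we define a vector $q_{\alpha,t}$ supported on the source rows. If
\[
t=(b+(M+2)a)d+r\qquad\text{with }b\ge0,\ 1\le r\le d,
\]
then $q_{\alpha,t}$ is a copy of $x_{a,r}$ placed on the antennas $(j,1),(j,2),(j,3)$ at the times $bd+1,\ldots,bd+d$. Otherwise $q_{\alpha,t}=0$. The nonzero vectors are orthonormal, and $q_{\alpha,t}$ is supported on times before $t$. Two different labels reach the same value of $b$ at times more than $M$ apart. Hence, with $t_0=(M+2)a_{\max}d$,
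\begin{equation}\label{eq:q}
q_{\alpha,t}\tp J_kq_{\alpha',t'}=(J_k')_{\alpha\alpha'}\,\delta_{tt'}
\qquad\text{if }t,t'>t_0\text{ and }|t-t'|\le M .
\end{equation}

Let $e_{i,t}$ be the coordinate vectors. The source and spare columns of $T_k$ are $\sigma_i(\eps)e_{i,t}$. To define the others, each sender starts the vector $u=\sqrt{1-\eps^2}\,q_{\alpha,t}$ on a \emph{path}, for every $(\alpha,t)$. The path visits test antenna $\alpha$ at time $t$, if the sender has test antennas. It then visits drain antenna $\alpha$ of level $p$ at time $t+p$ for $p=1,\ldots,M$, if the sender has drains. Visits outside the times $1,\ldots,n$ are skipped. At a visit to an antenna $i$ with parameters $(\sigma,\beta)$ at time $s$, we set
\[
\text{column }(i,s)\text{ of }T_k\ :=\ \sigma e_{i,s}+\beta u,
\qquad u\leftarrow\sigma u-\beta e_{i,s}.
\]
This is one Schalkwijk--Kailath step. Every test or drain column is defined exactly once, and $T_k$ is causal with the required diagonal blocks.

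To see that $\|T_k\|\le1$, form the matrix whose columns are the source and spare columns, the remaining $e_{i,s}$, and the initial vectors $u$. It is a contraction. Each visit rotates a pair of its columns, and $T_k$ results from deleting the columns $u$ at the end.

It remains to evaluate $H_{0k}$ on a column of $T_0$ and a column of $T_k$ with the same time $s>t_0+M$. A source column gives zero against any other kind of column. Against a source column it gives $\eps^2$ times an entry of $J_1$ or $J_2$. Columns from paths with different starting times give zero, by \eqref{eq:q} and because $H$ couples only equal times and levels. Two cases remain.

For two test columns $\alpha,\alpha'$, the value is
\[
\bigl(-\beta_0\beta_1+\beta_0\beta_1(1-\eps^2)\bigr)(J_k')_{\alpha\alpha'}=-\eps^2\beta_0\beta_1(J'_k)_{\alpha\alpha'} .
\]
For two drain columns of level $p$, consider the value of $H_{03}$ on the two vectors $u$ as they arrive at level $p$. At $p=1$ it is $r_1(1-\eps^2)D_{\alpha\alpha'}$. Since
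\[
\sigma_*^2r_p-\beta_*^4r_p/\sigma_*^2=\omega r_p=r_{p+1},
\]
it is within $\ell\eps^2$ of $r_pD_{\alpha\alpha'}$ for every $p$, by induction. The value on the two columns is therefore within $\ell\eps^2$ of $-\beta_*^2r_pD_{\alpha\alpha'}+\beta_*^2r_pD_{\alpha\alpha'}=0$.

All entries are thus at most $2\ell\eps^2$ in absolute value. Proposition~\ref{prop:linear} applies with $c=2\ell m$, which does not depend on $d$.
\end{proof}

\subsection{From Codes to Colorings}

\begin{prop}\label{prop:sound}
For every graph and every $\zeta>0$ there is a $\delta$ such that, for all sufficiently small $\eps$, the inequality $\CFB\ge C^*-\eps^3$ implies that the graph has a quantum 3-coloring of defect less than $\zeta$.
\end{prop}

\begin{proof}
For a given $\delta$, apply Theorem~\ref{thm:converse} with $\eta$ so small that every error below that vanishes with $\eta$ is at most $\delta^5$. Implied constants now depend only on the graph, and $o(1)$ refers to $\delta\to0$. Let $S_k$ be the block of $T_k$ with source rows and test columns. It is a square matrix of size $3\ell n$. Let $\tilde S_k$ be the block with source rows and drain columns.

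\emph{Step 1: The drains bound $S_0$.}
By (b), the block of $T_k$ with drain rows and drain columns is $\sigma_*I+\tilde L_k$ up to a negligible error in $\|\cdot\|_2$, where $\tilde L_k$ is strictly causal. By (a), its squared norm is at most $3\ell M(1+\eta)$. Hence $\|\tilde L_k\|_2^2\le3\ell M\beta_*^2+\delta^5$.

Sum the diagonal entries in (d) for the pair $(0,3)$ over the drain antennas. Strictly causal matrices contribute nothing against $\sigma_*I$, and the drain block of $H_{03}$ has norm $O(\beta_*^2)$. So
\[
\ip{\tilde S_0}{D\tilde S_3}=\beta_*^2\sum_{p=1}^Mr_p\tr D+O(M\beta_*^4+\delta^5).
\]
We have $\beta_*^2\sum_pr_p=\sigma_0\sigma_*^2(1-\omega^M)$. The quantities $\beta_*^2$, $M\beta_*^4$, and $\omega^M\le e^{-M\beta_*^2}$ are all $O(\delta^5)$. Thus
\[
\ip{\tilde S_0}{D\tilde S_3}=\sigma_0\tr D+O(\delta^5).
\]
Property (a) gives
\[
\ip{\tilde S_3}{D\tilde S_3}\le\tr D+\delta^5,\qquad
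\ip{S_0}{DS_0}+\ip{\tilde S_0}{D\tilde S_0}\le\tr D+\delta^5 .
\]
By the Cauchy--Schwarz inequality, $\ip{\tilde S_0}{D\tilde S_0}\ge\sigma_0^2\tr D-O(\delta^5)$. Hence $\ip{S_0}{DS_0}\le\beta_0^2\tr D+O(\delta^5)$. As $\beta_0^2$ is of order $\delta^4$, the matrix $S=S_0/\beta_0$ satisfies
\begin{equation}\label{eq:price}
\ip S{DS}\le\tr D+O(\delta).
\end{equation}

\emph{Step 2: The tests align the senders.}
In the same way, the test-by-test blocks of $T_0$ and $T_k$, $k=1,2$, are $\sigma_0I+L_0$ and $\sigma_1I+L_k$ up to negligible errors. Here $L_0,L_k$ are strictly causal, $\|L_0\|_2=O(\beta_0)$, and $\|L_k\|_2=O(1)$. The test block of $H_{0k}$ has norm $O(\beta_0/\sigma_1)$. So (d) gives $\overline{S_0\tp J_kS_k}=\beta_0\beta_1J_k'+O(\beta_0^2/\sigma_1+\delta^5)$, and therefore
\begin{equation}\label{eq:tests}
\overline{S\tp J_kS_k}=J_k'+O(\delta),\qquad k=1,2 .
\end{equation}
By (a), $\ip{S_k}{BS_k}\le\tr B+o(1)$ for $k=1,2$ and $B\in\{I,J_1,J_2\}$.

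The trace of \eqref{eq:tests} for $k=1$, together with \eqref{eq:price}, gives $\ip{S-S_1}{D(S-S_1)}=o(1)$ and $\ip{S_1}{DS_1}=\tr D+o(1)$. In particular $\|S-S_1\|_2=o(1)$. The trace for $k=2$ then gives $\ip{S_1}{J_2S_2}=\tr J_2+o(1)$, whence $\|S_1-S_2\|_2=o(1)$.

The matrix $(1+\eta)I-\E S_1S_1\tp$ is positive semidefinite, and its trace against $D\succeq I$ is $o(n)$. So its trace is $o(n)$. We conclude that
\[
\|S_1\|_2^2=3\ell+o(1),\qquad\ip{S_1}{S_2}=3\ell+o(1).
\]

\emph{Step 3: The common matrix is nearly orthogonal.}
Apply (c) to senders $1$ and $2$, with $B$ the identity between their source antennas. This gives $\|S_1\tp S_2\|_2^2\le3\ell+o(1)$. Since $S_1\tp S_2$ is square of size $3\ell n$,
\[
\|S_1\tp S_2-I\|_2^2=\|S_1\tp S_2\|_2^2-2\ip{S_1}{S_2}+3\ell=o(1).
\]
Let $\Omega$ be an orthogonal polar factor of $S_1$. Every singular value $s$ satisfies $(s-1)^2\le|s^2-1|$, so
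\[
\|S_1-\Omega\|_2^2\le\frac1n\E\tr|S_1\tp S_1-I|
\le\|S_1\|_2\|S_1-S_2\|_2+\sqrt{3\ell}\,\|S_1\tp S_2-I\|_2=o(1).
\]
Hence \eqref{eq:tests} becomes
\begin{equation}\label{eq:orth}
\overline{\Omega\tp D\Omega}=D+o(1),\qquad\overline{\Omega\tp J_2\Omega}=J_2'+o(1).
\end{equation}

\emph{Step 4: The coloring.}
The first relation in \eqref{eq:orth} gives
\[
\|D\Omega-\Omega D\|_2^2=2\tr D^2-2\tr\bigl(\overline{\Omega\tp D\Omega}\,D\bigr)=o(1).
\]
Partition $\Omega$ into $3n\times3n$ blocks $\Omega_{jj'}$ according to triples. The commutator has blocks $(j-j')\Omega_{jj'}$, so the off-diagonal blocks have norm $\|\Omega_{jj'}\|_2=o(1)$. Each diagonal block is then a contraction with $\|\Omega_{jj}\|_2^2=3-o(1)$, and so is within $o(1)$ of an orthogonal matrix $\Omega_j$. We may replace $\Omega$ by $\bigoplus_j\Omega_j$ in \eqref{eq:orth}.

Let $\Omega_{j,a}$ be the $3n\times n$ submatrix of $\Omega_j$ formed by the columns of label $a$. If $a$ belongs to distinct triples $j$ and $j'$, the second relation in \eqref{eq:orth} says that $\ip{\Omega_{j,a}}{\Omega_{j',a}}=1+o(1)$. Therefore
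\begin{equation}\label{eq:agree}
\|\Omega_{j,a}-\Omega_{j',a}\|_2=o(1).
\end{equation}
For a vertex $v$ with triple $j(v)$, put $\Pi_{v,c}=\Omega_{j(v),(v,c)}\Omega_{j(v),(v,c)}\tp$. This is a quantum 3-coloring in dimension $3n$.

For an edge $uv$ and a color $c$, let $j$ be the triple containing $(u,c)$ and $(v,c)$. Then $\Omega_{j,(u,c)}\tp\Omega_{j,(v,c)}=0$, and all the $\Omega_{j,a}$ have operator norm one. By \eqref{eq:agree},
\[
\frac1n\E\tr(\Pi_{u,c}\Pi_{v,c})=\bigl\|\Omega_{j(u),(u,c)}\tp\Omega_{j(v),(v,c)}\bigr\|_2^2=o(1).
\]
The expected defect is thus less than $\zeta$ for small $\delta$, and so is the defect of some realization.
\end{proof}

\subsection{Uncomputability}

\begin{theorem}\label{thm:main}
Fix $K\ge4$, and consider the rational Gaussian multiple access channels with $K$ senders and noiseless feedback.
\begin{enumerate}
\item[(i)] The set of pairs (channel, $r$) with $r\in\mathbb Q$ and $\CFB<r$ is not recursively enumerable. Equivalently, no algorithm lists, for each channel, rational upper bounds on $\CFB$ whose infimum is $\CFB$.
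\item[(ii)] For every constant $\Delta>0$, no algorithm returns, for each channel, a rational number within $\Delta$ of $\CFB$.
\end{enumerate}
\end{theorem}

\begin{proof}
Senders beyond the first four are given only a spare antenna, which changes nothing in the proofs above.

Given a Turing machine, compute the graph of Lemma~\ref{lem:color}. Enumerate all triples $(\delta,\eps,r)$ in which $\eps\le\eps_0$ is a positive rational, $\eps_0$ is as in Proposition~\ref{prop:complete}, and $r<C^*-\eps^3$ is rational. Each triple specifies a rational channel and a threshold. If the machine halts, Proposition~\ref{prop:complete} shows that $\CFB>r$ for every triple. If it does not, apply Proposition~\ref{prop:sound} with $\zeta$ equal to the infimum of the defects. It shows that $\CFB<r$ for some triple. An enumeration of the set in (i) would therefore enumerate the machines that do not halt, which is impossible.

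For (ii), place $L$ independent copies of a channel in parallel, with powers $LP_k$. The result is a rational $K$-sender channel of capacity $L\,\CFB$. Indeed, one can run a code on each copy. Conversely, a code for the parallel channel can be run on the original one, with $L$ successive uses in place of each parallel use. An algorithm with error $\Delta$ would thus give approximations with error $\Delta/L$ for every $L$, contradicting (i).
\end{proof}

\section{Concluding Remarks}

With one sender, the limit in the Cover--Pombra formula can be removed, and finite-order noise leads to a finite-dimensional problem. With four senders the limit cannot be removed, even when the noise has no memory. The obstruction is the freedom to choose, across a block of unbounded length, the directions in which each sender refines the receiver's knowledge. Theorem~\ref{thm:converse} shows that nonlinear codes cannot escape the resulting matrix problem. The negative conclusion carries over to the capacity region, and to any class of channels with memory that contains ours.

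Three questions remain.
\begin{enumerate}
\item Is the feedback capacity computable for two or three senders with multiple antennas? Our proof uses two independent senders in (c), one to compare them, and one for the drains.
\item Our channels have more antennas as the graph grows, and we have not exhibited a single channel whose capacity is a noncomputable number. Does one exist, as it does for relay networks~\cite{Wyd}?
\item Is the capacity computable for the scalar channel $Y=X_1+\cdots+X_K+Z$ with arbitrary powers, or with autoregressive moving average noise? There the senders are strongly coupled, and the expansion of Section~\ref{sec:converse} does not apply.
\end{enumerate}

\end{document}
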